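# Tautological Gromov–Witten classes of surfaces with a holomorphic two-form, non-uniruled threefolds, and minimal varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Faber and Pandharipande proved that the relative Gromov–Witten classes of $\mathbf P^1$ are tautological. We prove that the Gromov–Witten classes of a smooth projective variety are tautological in cohomology if it is a surface with $p_g>0$, a threefold that is not uniruled, or a variety of dimension at least three with nef canonical class. All genera, curve classes and insertions are allowed.

## 1. Introduction

Varieties are complex, and (co)homology has rational coefficients. For a smooth projective variety $X$ and $\gamma_i\in H^*(X)$, put
$$\Omega^X_{g,\beta}(\gamma_1,\dots,\gamma_n)=\rho_*\Big(\prod_i \mathrm{ev}_i^*\gamma_i\cap[\overline M_{g,n}(X,\beta)]^{vir}\Big)\in H_*(\overline M_{g,n}).$$
We call $X$ *tautological* if all these classes lie in the tautological ring. The classes with descendent insertions then do too. Levine and Pandharipande conjectured that every $X$ is tautological ([LvP], in the form given in [ABPZ]). Cohomology is the right setting for general targets, since the Chow version with insertions already fails for elliptic curves.

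### Previous results

- Faber and Pandharipande [FP] proved the statement in Chow for $\mathbf P^1$ relative to any set of points.
- Toric and homogeneous varieties are tautological by virtual localization [GP].
- Janda [Ja] extended [FP], in cohomology, to all target curves.
- Argüz, Bousseau, Pandharipande and Zvonkine [ABPZ] treated complete intersections in projective space. Their §0.7 lists the other known cases, including Calabi–Yau varieties, birationally ruled surfaces, Enriques surfaces and products. It also mentions work in progress of Maulik and Ranganathan on the class without insertions for a large class of surfaces.
- The strongest result I know is due to Maulik and Ranganathan [MR]. A variety is tautological if it has a simple normal crossings degeneration with tautological strata. This covers complete intersections in products of projective spaces and in many toric varieties.

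### New results

**Theorem A.** *A smooth projective variety $X$ is tautological in each of the following cases.*

1. *$X$ is a surface with $p_g(X)>0$.*
2. *$X$ is a threefold that is not uniruled.*
3. *$\dim X\ge3$ and $K_X$ is nef.*

**Theorem B.** *Let $d\ge3$. If all smooth projective varieties of dimension less than $d$ are tautological, then so is every smooth projective $d$-fold of non-negative Kodaira dimension.*

Theorem A requires no torus action on $X$ and no degeneration of $X$ to simpler varieties. It therefore applies to rigid targets, such as compact ball quotient surfaces with $p_g>0$. In (1), the canonical divisors may all be singular or non-reduced.

The relative classes of a smooth pair $(X,D)$ are tautological when $X$ and $D$ are [MP, MR]. So the relative statement of [FP] holds in cohomology for every smooth curve on a surface with $p_g>0$. It also holds for every smooth surface with $p_g>0$ in a non-uniruled threefold.

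I do not prove the full conjecture. In particular, non-ruled surfaces with $p_g=0$ and general uniruled threefolds are not treated.

### Method

Part (3) is a short consequence of Janda's theorem. Part (2) and Theorem B need a localization relation that eliminates curve classes of negative degree on a tautological divisor (§3). A related use of minimal models in genus zero appears in [At].

For (1), Lee and Parker [Le, LP1] localize the theory to a canonical divisor. A smooth reduced canonical curve contributes the theory of a curve with a theta characteristic, and §4 shows that this theory is tautological. In §5 we improve an arbitrary canonical divisor by deforming only a neighbourhood of it. Kiem and Li [KL] announced such a use of germs for a class of surfaces including those with a reduced canonical divisor. The proof is completed in §6.

## 2. Standard tools

Unstable spaces $\overline M_{g,n}$ are regarded as points. Tautological classes are preserved by products, by push-forward along gluing and forgetful maps, and by forgetful pull-back. We call these *tautological operations*.

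**(F1)** All homology of $\overline M_{0,n}$ [Ke] and of $\overline M_{1,1}$ is tautological. So are all classes $\Omega^X_{g,0}$, which are polynomials in $\lambda$ classes.

**(F2)** All absolute and relative descendent classes of a target curve are tautological [Ja, Theorem 1].

**(F3)** A *twisted class of type $(g,\beta)$* is a class
$$\rho_*\Big(P\cdot\prod_i\psi_i^{a_i}\mathrm{ev}_i^*\gamma_i\cap[\overline M_{g,n}(X,\beta)]^{vir}\Big),$$
where $P$ is a polynomial in Chern characters of complexes $R\pi_*f^*V$, for vector bundles $V$ on $X$. Apply Mumford's Grothendieck–Riemann–Roch formula [CG], the comparison of $\psi$ classes [KM], and the splitting axiom. They express a twisted class, by tautological operations, in terms of classes $\Omega^X_{g',\beta'}$ with $g'\le g$ and $\beta-\beta'$ effective or zero.

If $\beta\ne0$, the insertions of the terms of type $(g,\beta)$ arise from $(\gamma_i)$ by adjoining even classes and multiplying entries together. The new entries come from Grothendieck–Riemann–Roch, and the products come from contracted rational components.

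**(F4)** Let $\mathcal X$ be a smooth projective variety, flat over a smooth projective curve, with simple normal crossings singular fibres. If all strata of one singular fibre are tautological, then so are the smooth fibres [MR, Theorem C].

**(F5)** We use virtual localization [GP] for $\mathbf C^*$-actions in which two fixed components are joined by invariant lines parametrized by a smooth projective variety. The fixed loci of stable maps to the union of these components and lines are indexed by graphs. Each graph contributes a gluing of twisted classes of the fixed components. The insertions at the edges are pushed forward from the parameter variety.

In particular, if $V$ is a vector bundle on $Y$, and $Y$ and $\mathbf P(V)$ are tautological, then $\mathbf P(V\oplus\mathcal O)$ is tautological.

## 3. Dimension at least three

**Lemma 3.1.** *If $\beta\neq0$ and $\operatorname{vdim}\overline M_{g,0}(X,\beta)\le0$, then all classes $\Omega^X_{g,\beta}(\gamma_1,\dots,\gamma_n)$ are tautological.*

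*Proof.* The $n$-pointed virtual class is the flat pull-back of the unpointed one. So it is zero or a combination of irreducible components of the fibres over finitely many stable maps $f:C\to X$.

Such a component is determined by a distribution of the markings among the components of $C$. Let $C_v$ be the normalized components, and let $q_v\subset C_v$ be the preimage of the nodes. The component of the fibre is the birational image of $\prod_vM_v$. Here $M_v$ is the space of pointed stable maps of degree one and genus $g(C_v)$ to $C_v$, relative to $q_v$.

The spaces $M_v$ are unobstructed. The insertions pull back to insertions from the $C_v$, and $\rho$ factors through gluing. Now apply (F2). ∎

**Proposition 3.2.** *Let $H$ be ample on $X$, and let $i:E\hookrightarrow X$ be a smooth connected tautological divisor. Suppose that $E\cdot\beta<0$ and that all $\Omega^X_{g',\beta'}$ with $H\cdot\beta'<H\cdot\beta$ are tautological. Then all $\Omega^X_{g,\beta}$ are tautological.*

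*Proof.* **Step 1: the induction.** We induct on $g$, starting from (F1). For a list $\gamma$ of homogeneous insertions, set
$$\delta(\gamma)=2\operatorname{vdim}\overline M_{g,0}(X,\beta)+\sum_{\deg\gamma_a>0}(2-\deg\gamma_a).$$
Unit insertions correspond to forgetful pull-backs, so $\Omega^X_{g,\beta}(\gamma)=0$ when $\delta(\gamma)<0$. For fixed $g$ we induct on $\delta=\delta(\gamma)$.

We may assume that every $\gamma_a$ has positive degree. (If $g=1$ and all insertions are units, the class is pulled back from $\overline M_{1,1}$.) Then $\Omega^X_{g,\beta}(\gamma)$ lies in $H_\delta(\overline M_{g,n})$.

Adjoining even classes and multiplying entries do not increase $\delta$. Hence (F3) and the induction give:

(∗) Every twisted class of type $(g,\beta)$ whose insertions $\gamma'$ satisfy $\delta(\gamma')<\delta$ is tautological.

**Step 2: a relation.** Let $W$ be the blow-up of $X\times\mathbf P^1$ along $E\times\{0\}$, with $\mathbf C^*$ acting through $\mathbf P^1$. Fan and Lee [FL] use this space for quantum Lefschetz.

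The fixed components are $X_\infty$, the strict transform $X_0\cong X$, and a section $E_*\cong E$ of the exceptional divisor $\widetilde E\to E$. The normal bundle of $X_0$ is $\mathcal O(-E)$; call its weight $t$. The fibres of $\widetilde E\to E$ join $X_0$ to $E_*$. Let $e$ be their class.

For $j\ge0$, put $\beta_j=\beta+je$, with $\beta$ placed in $X_0$. A connected curve of this class lies in a fibre of $W\to\mathbf P^1$. Since $\widetilde E\cdot\beta_j=E\cdot\beta-j<0$, it lies over $0$.

Pull back the $\gamma_a$ to $W$. The equivariant class $\Omega^W_{g,\beta_j}(\gamma)$ is polynomial in $t$. The virtual dimension for $(W,\beta_j)$ exceeds that for $(X,\beta)$ by $\chi+j$, where $\chi=1-g-E\cdot\beta$. So the component of this class in $H_\delta(\overline M_{g,n})$ is a multiple of $t^{-\chi-j}$. It therefore vanishes for large $j$.

**Step 3: localization.** We compute this component modulo tautological classes. If a graph has no vertex of type $(g,\beta)$ over $X_0$, its contribution is tautological by (F3), the hypotheses, and the induction on $g$.

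Suppose there is such a vertex $v$. The rest of the curve consists of rational trees attached to $v$, each mapping to a fibre of $\widetilde E\to E$. Consider a tree carrying the markings in a set $I$. It contributes genus zero classes, together with insertions at $v$ of the form
$$\psi^b\, i_*\Big(\eta\cdot i^*\prod_{a\in I}\gamma_a\Big),\qquad \eta\in H^{\mathrm{even}}(E).$$
If $I\neq\emptyset$ or $\deg\eta>0$ for some tree, the insertions at $v$ have smaller $\delta$, and (∗) applies.

In the remaining terms, every tree is unmarked and inserts a multiple of $\psi^b[E]$. Such a term has homological degree $\delta$ only if all $b$ are zero and we take the leading term $t^{-\chi}$ of the inverse Euler class at $v$.

Let $c_kt^{-k}$ be the coefficient of $\psi^0[E]$, summed over unmarked trees of total degree $k$. It is obtained from the localization weights by setting $c_1(N_{E/X})=0$. So $c_k$ is a universal constant. By the divisor equation, the relation of Step 2 says that $\kappa_j\,\Omega^X_{g,\beta}(\gamma)$ is tautological for large $j$, where
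$$\sum_j\kappa_jq^j=\exp\Big((E\cdot\beta)\sum_{k\ge1}c_kq^k\Big).$$

**Step 4: the coefficient.** Make the same computation with $X=\mathbf P^1$, $E$ a point, $\beta=[\mathbf P^1]$ and $g=n=0$. The fixed loci over $0$ contribute exactly $\kappa_jt^{-j}$ to the integral of $1$. The virtual dimension is $j$, so this integral vanishes for $j\ge1$. The only other fixed map is $X_\infty$, which occurs for $j=1$ and contributes $-1/t$.

Thus $\exp(\sum c_kq^k)=1+q$. In general, therefore,
$$\kappa_j=\binom{E\cdot\beta}{j},$$
which is non-zero for every $j$ when $E\cdot\beta<0$. ∎

**Theorem 3.3.** *Let $\dim X\ge3$. Suppose that $K_X$ is numerically the sum of a nef class and $\sum a_iE_i$, where $a_i\ge0$ and the $E_i$ are smooth connected tautological divisors. Then $X$ is tautological.*

*Proof.* Induct on $H\cdot\beta$. By (F1), assume $g\ge1$ and $\beta\ne0$. If $K_X\cdot\beta\ge0$, then
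$$\operatorname{vdim}\overline M_{g,0}(X,\beta)=(\dim X-3)(1-g)-K_X\cdot\beta\le0,$$
and Lemma 3.1 applies. Otherwise $E_i\cdot\beta<0$ for some $i$, and Proposition 3.2 applies. ∎

Theorem A(3) is the case with no $E_i$.

*Proof of Theorem A(2) and Theorem B.* Let $Y\subset X$ be smooth, with normal bundle $V$. Apply (F4) to the deformation to the normal cone of $Y$, and use (F5). This shows that $X$ is tautological if $\mathrm{Bl}_YX$, $Y$ and $\mathbf P(V)$ are.

In dimension three, $Y$ is a point or a curve, and $\mathbf P(V)$ is a plane or a ruled surface, so both are tautological. In Theorem B they are tautological by hypothesis. In both cases we may therefore replace $X$ by an iterated blow-up in smooth centres.

For Theorem B, blow up until some pluricanonical divisor has smooth components, and apply Theorem 3.3.

A non-uniruled threefold $X$ has a minimal model $X'$, with terminal singularities and $K_{X'}$ nef [Mo]. After blowing up, there is a birational morphism $\varphi:X\to X'$ with smooth exceptional prime divisors $E_i$, and
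$$K_X=\varphi^*K_{X'}+\sum a_iE_i,\qquad a_i>0.$$
Exceptional divisors over canonical threefold singularities are birationally ruled [Re, §2]. Hence they are tautological [ABPZ, §0.7], and Theorem 3.3 applies. ∎

## 4. Spin curves

### 4.1. An Euler class

The following construction is a real version of the Polishchuk–Vaintrob construction of Witten's class [PV].

Let $\pi:C\to M$ be a projective family of twisted nodal curves, $L$ a line bundle on $C$, and $p:L^{2}\to\omega_\pi$ a homomorphism. Assume that $w\mapsto pw$ is injective on $H^0(L)$ in every fibre.

Represent $R\pi_*L$ by a complex of vector bundles $d:A\to B$. We also allow continuous complexes homotopy equivalent to an algebraic one. A continuous bilinear form $c:A\otimes B\to\mathbf C$ is *admissible* if:

- $c(a,da)=0$ for all $a$;
- for $a\in\ker d=H^0(L)$, the value $c(a,b)$ is the Serre pairing of $pa$ with $[b]\in H^1(L)$.

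Admissible forms make up a convex set. To construct one, choose a continuous chain map $(j_0,j_1)$ from $A\to B$ to the fibrewise Dolbeault complex of $L$ that induces the given identifications of cohomology. We require the forms $j_1b$ to be supported away from the nodes.

Such maps exist locally on $M$. Use the complex $\pi_*L(\Sigma)\to\pi_*(L(\Sigma)|_\Sigma)$ for an ample divisor $\Sigma$ of smooth points, and remove principal parts with cut-off functions. A partition of unity gives a global map. Then
$$c(a,b)=\int p\,j_0(a)\wedge j_1(b)\tag{1}$$
is admissible by Stokes' theorem.

Choose a Hermitian metric on $B$, and define $a^\sharp\in B$ by $c(a,b)=\langle b,a^\sharp\rangle$. The real-linear map
$$s(a)=da+a^\sharp$$
satisfies $c(a,s(a))=|a^\sharp|^2$. If $s(a)=0$, then $a^\sharp=0$ and $da=0$. Serre duality gives $pa=0$, so $a=0$. Thus $s$ is injective. Define
$$\varepsilon=e(B/sA)\in H^*(M),$$
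using the complex orientations of $A$ and $B$.

By convexity, $\varepsilon$ is independent of $c$ and of the metric. Two choices of complex become isomorphic after adding acyclic summands, and these do not change $B/sA$. So $\varepsilon$ depends only on $R\pi_*L$ and the fibrewise Serre pairing. It commutes with base change, is multiplicative for disjoint unions, and is unchanged when $p$ is multiplied by a non-zero constant.

**Lemma 4.1.** *Suppose that the family has a distinguished node with ordered branches.*

1. *If $L$ has non-trivial monodromy at the node, then normalizing the node does not change $\varepsilon$.*
2. *Suppose that the monodromy is trivial and that $p$ is non-zero at the node. Let $L^+=L$, and obtain $L^-$ by changing the gluing by $-1$. If both satisfy the injectivity assumption, then $\varepsilon(L^-)=-\varepsilon(L^+)$.*

*Proof.* In (1), neither $R\pi_*L$ nor the pairing changes.

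For (2), take $A\to B$, the chain map $j$, and the form (1) on the normalization. Let $x,y$ be the two preimages of the node, and let $\ell$ be the fibre of $L$ at the node. Put
$$u_\pm(a)=j_0a(x)\mp j_0a(y)\in\ell .$$
Then $(d,u_\pm):A\to B\oplus\ell$ represents $R\pi_*L^\pm$.

Stokes' theorem gives $c(a,da)=r(u_+a,u_-a)$. Here $r$ is a non-degenerate form on $\ell$, a constant multiple of the residue of $p$. Every class in $H^1(L^\pm)$ has a representative $(b,0)$, so the form
$$c^\pm(a,(b,\lambda))=c(a,b)-r(u_\mp a,\lambda)$$
is admissible for $L^\pm$.

Choose the metric on $\ell$ for which $r$ corresponds to an antilinear involution $\sigma$. Then
$$s_\pm(a)=(da+a^\sharp,\ u_\pm a-\sigma u_\mp a).$$
Hence $s_-=(\mathrm{id}\oplus(-\sigma))\circ s_+$. The map $-\sigma$ reverses the orientation of $\ell$, so the two cokernels are isomorphic with opposite orientations. ∎

### 4.2. Spin classes

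A *spin curve* is a smooth connected projective curve $D$ with a line bundle $N$ and an isomorphism $N^2\cong K_D$. On $\overline M_{g,n}(D,d)$, with $d>0$, take $L=f^*N$ and $p=df$. A section killed by $p$ vanishes on the non-contracted components and is locally constant on the others, so it is zero. The *spin classes* are
$$\rho_*\Big(\varepsilon\cdot\prod_i\psi_i^{a_i}\mathrm{ev}_i^*\gamma_i\cap[\overline M_{g,n}(D,d)]^{vir}\Big).$$

**Theorem 4.2.** *A spin class is tautological if all $\gamma_i$ have positive degree, or if all $a_i$ are zero.*

The second case follows from the first and (F1), by forgetful pull-back. From now on, insertions in this section have positive degree.

The classes are deformation invariant, and spin curves of given genus and parity form a connected family [Co]. So it suffices to treat one spin curve of each genus and parity.

For $D=\mathbf P^1$ we have $H^0(f^*N)=0$. Thus $\varepsilon=e(R^1\pi_*f^*\mathcal O(-1))$, and (F2) and (F3) apply.

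**Lemma 4.3.** *Let $N$ be a torsion line bundle on a genus one curve $F$. Write $\overline M_{g,n}(F,d)=M'\sqcup M''$, where $M'$ is the locus on which $f^*N$ is trivial. The descendent classes of $M'$ and of $M''$ are tautological. On $M''$, the sheaf $R^1\pi_*f^*N$ is a vector bundle with Euler class $(-1)^{g-1}\lambda_{g-1}$.*

*Proof.* Let $F'\to F$ be the cyclic étale cover defined by $N$. The stable maps to $F'$ form a finite étale cover of $M'$ of constant degree, compatibly with virtual classes. Apply (F2) to $F'$ and $F$.

A non-trivial torsion line bundle on a connected nodal curve has no sections. Grothendieck–Riemann–Roch gives $\mathrm{ch}\,R\pi_*f^*N=\mathrm{ch}\,R\pi_*\mathcal O$, which proves the last claim. ∎

For a spin curve of genus one, this computes $\varepsilon$ on $M''$. On $M'$, take $A=\pi_*L$, a torsion line bundle, and $B=\mathbb E^\vee\otimes A$, where $\mathbb E$ is the Hodge bundle. The differential is zero and $s$ is antilinear, so $\varepsilon=-(-1)^{g-1}\lambda_{g-1}$. This proves Theorem 4.2 for targets of genus at most one.

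### 4.3. Degeneration

Take spin curves $(D_i,N_i)$ with points $q_i$, for $i=1,2$. Join them by a twisted node with stabilizer $\mu_2$, and choose a smoothing with smooth total space. The bundles $N_i(q_i/2)$ glue and extend to a square root $\mathcal N$ of the relative dualizing sheaf. The general fibre is a spin curve $(D,N)$ whose genus and parity are the sums of those of the pieces [Co].

We use the stable maps to twisted expansions of Abramovich and Fantechi [AF], both for this family and for the pairs $(D_i(\sqrt{q_i}),q_i)$. Put $L=f^*\mathcal N$.

The maps are transverse over the nodes and relative points of the target. Hence $df$ defines $p$, with simple poles at the relative markings, and $p$ is non-zero at the nodes lying over target nodes. At a point where the coarse map has contact order $\nu$, the monodromy of $L$ is $(-1)^\nu$.

For relative maps we allow only odd contact orders at the relative markings. We push $L$ forward to the curve on which these markings are untwisted, which removes the poles of $p$. The injectivity assumption holds as before. This defines $\varepsilon$ on the whole family, and it defines *relative spin classes*.

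**Proposition 4.4.** *The degree $d$ spin classes of $D$ satisfy the usual degeneration formula, with the sum restricted to ordered partitions $\nu$ of $d$ into odd parts. The weight of $\nu$ is $\prod_a\zeta_{\nu_a}/\ell(\nu)!$, for positive constants $\zeta_1,\zeta_3,\dots$. Relative spin classes with disconnected domain are products of connected ones.*

For spin Hurwitz numbers, such a formula is due to Lee and Parker [LP3]. A formula of this kind for general invariants is conjectured in [GKLS].

*Proof.* The identities of virtual classes in [AF, §5] write the class of the special fibre as a sum over splittings. Each term lives on a stack $\mathcal K$ of pairs of relative maps with gluing data. This stack is étale over the product of the two relative spaces and carries the pulled-back virtual class. The weights have the stated form. Cap these identities with $\varepsilon$.

Suppose that a contact order is even. Compose the gluing at that node with a generator of the stabilizer of the target node. This is an automorphism of $\mathcal K$ over the product, and it changes the gluing of $L$ by $-1$. It preserves the virtual class, the insertions and $\rho$. By Lemma 4.1(2) it changes the sign of $\varepsilon$. So the term vanishes.

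If all contact orders are odd, Lemma 4.1(1) gives $\varepsilon=\varepsilon_1\varepsilon_2$.

The product rule for virtual classes is proved in [AF, §4]. The map to the product of connected spaces only contracts trivial cylinders. This changes neither $R\pi_*L$ nor its pairing, so $\varepsilon$ is pulled back. ∎

### 4.4. Eliminating the relative classes

We do not need to know that relative spin classes are tautological. We eliminate them by linear algebra in a category of curves.

The objects are finite sets. A morphism $I\to J$ is a sum of homology classes on products $\prod_v\overline M_{g_v,n_v}$, indexed by types of possibly disconnected curves marked by $I\sqcup J$. We allow infinite sums with finitely many terms in each homological degree. Composition is gluing followed by stabilization. Thus $\overline M_{0,2}$ gives identities, and gluing $\overline M_{0,1}$ forgets a marking. The transpose exchanges $I$ and $J$. We adjoin direct sums and images of idempotents of degree zero.

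Tautological morphisms are closed under composition and transposition. They include all morphisms of degree zero.

Fix $d>0$. Form $\bigoplus_\nu\{1,\dots,\ell(\nu)\}$, over ordered partitions of $d$ into odd parts. Let $V$ be the image of the idempotent that averages over reorderings.

Fix insertions on $D$. We may assume that each extends to a class on the special fibre that restricts to zero on one of the $D_i$. Let $I_i$ be the set of markings thus assigned to $D_i$. Sum over all disconnected domains with no contracted connected component. The relative spin classes give morphisms $R_i:I_i\to V$. By Proposition 4.4, the spin class of $D$ is, up to a Koszul sign,
$$R_2^T\Lambda R_1,$$
where $\Lambda$ acts by a positive scalar on each partition type.

For $k=(k_1,\dots,k_l)$, let $P_k:V\to\{1,\dots,l\}$ be the relative spin class of $(\mathbf P^1,\infty)$ with insertions $\tau_{k_i}=\psi_i^{k_i}\mathrm{ev}_i^*[\mathrm{pt}]$. We call its connected terms *caps*.

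Consider a cap of genus $g$ and degree $d'$, with contact orders $2j_1+1,\dots,2j_\ell+1$. The relative space without interior markings has virtual dimension $2g-2+d'+\ell$. The complex degree of $\varepsilon$ is half of this. So the cap has complex dimension
$$(g+\ell-1)+\sum_a j_a-\sum_i k_i.\tag{2}$$
In particular, the only cap of dimension zero without insertions is the rational cap of degree one. We call it the *disc*.

**Lemma 4.5.** *The rational cap $a_k$ with one contact point, of order $2k+1$, and one insertion $\tau_k$ is a non-zero number.*

*Proof.* Consider the connected genus zero spin invariants of $\mathbf P^1$ in degree $k+l+1$:
$$M_{kl}=\langle\tau_k\tau_l\rangle,\qquad T_{kl}=\langle\tau_k\tau_l\tau_0\rangle.$$
The divisor equation gives $T_{kl}=(k+l+1)M_{kl}$, and $T_{00}=1$.

At a node between two non-constant parts, $\varepsilon$ acquires the factor $c_1(\mathcal O(-1))$. So the diagonal is replaced by $-\mathrm{pt}\otimes\mathrm{pt}$. The topological recursion relation then gives $T_{kl}=-M_{k-1,0}T_{0l}$ for $k\ge1$. Terms with a constant part vanish because $\mathrm{pt}^2=0$. Solving these equations gives
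$$M_{kl}=\frac{(-1)^{k+l}}{k!\,l!\,(k+l+1)}.$$
This is a rescaled Hilbert matrix, so its leading principal minors are non-zero.

Now degenerate $\mathbf P^1$ with one insertion on each side. All unmarked components are discs, so the two marked components meet at one node. Let its contact order be $2j+1$. By (2), the component carrying $\tau_k$ has $k-j$ further contact points, all of order one. Hence
$$M_{kl}=\sum_jA_{kj}\,\zeta_{2j+1}A_{lj},$$
with $A_{kj}=0$ for $j>k$ and $A_{kk}=a_k$. Taking leading principal minors proves the lemma. ∎

**Lemma 4.6.** *There are finitely many degree zero morphisms $Q_k$ such that $P=\sum_kQ_kP_k$ has degree zero part $\mathrm{id}_V$.*

*Proof.* Let $P_k^0$ be the degree zero part of $P_k$. Let $\mathcal I$ be the set of finite sums $\sum Q_kP_k^0$, with $Q_k$ of degree zero and arbitrary target.

For $k=(k_1,\dots,k_l)$ with $\sum(2k_i+1)\le d$, define $\Phi_k:V\to\{1,\dots,l\}$ as follows. Project to the partition $(2k_1+1,\dots,2k_l+1,1,\dots,1)$, and forget the markings of the added ones. We show that $\Phi_k\in\mathcal I$, by lexicographic induction on $(\sum k_i,\,l)$.

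Take a term of $P_k^0$, with contact orders $2j_a+1$. Every component has dimension zero, so (2) gives $\sum j_a\le\sum k_i$. If the inequality is strict, the term factors through $\Phi_j$, which lies in $\mathcal I$ by induction.

If equality holds, every component is rational with one contact point, and its $j_a$ is the sum of the $k_i$ that it carries. If two insertions share a component, the term factors through $\Phi_{k'}$ for a shorter sequence $k'$ with the same sum.

The remaining terms add up to a non-zero multiple of $(\prod_i a_{k_i})\Phi_k$. By Lemma 4.5, $\Phi_k\in\mathcal I$.

Finally, $\mathrm{id}_V$ is a sum of morphisms factoring through the $\Phi_k$ with $\sum(2k_i+1)=d$. ∎

*Proof of Theorem 4.2.* Induct on the genus $h\ge2$ of $D$. Take $D_1$ of genus $1$ and $D_2$ of genus $h-1$. Both parities arise in this way.

Apply Proposition 4.4 to the degenerations of $D_i$ to $D_i\cup\mathbf P^1$ and of $\mathbf P^1$ to $\mathbf P^1\cup\mathbf P^1$. It shows that $P_k\Lambda R_i$ and $P_k\Lambda P_{k'}^T$ are absolute spin classes of $D_i$ and of $\mathbf P^1$. By induction, $P\Lambda R_i$ and $G=P\Lambda P^T$ are tautological.

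The degree zero parts of $P$ and $G$ are $\mathrm{id}_V$ and $\Lambda$. By the geometric series, both morphisms are invertible and $G^{-1}$ is tautological. Therefore
$$R_2^T\Lambda R_1=(P\Lambda R_2)^T\,G^{-1}\,(P\Lambda R_1)$$
is tautological. Its connected terms are the spin classes of $D$. ∎

## 5. Improving the canonical divisor

A *germ* is a complex surface $U$ with a holomorphic two-form $\theta$ whose divisor $Z$ is compact. We shrink $U$ around $Z$ freely, and assume that it retracts to $Z$.

The germ is *nef* if $Z\cdot C\ge0$ for every component $C$ of $Z$. It is *fibred* if it has a holomorphic submersion $z:U\to\mathbf P^1$ that is finite on $Z$. The *defect* of a fibred germ is $\deg Z-\deg Z_{\mathrm{red}}$, with degrees taken over $\mathbf P^1$.

A *perturbation* is a sequence $(J_i,\theta_i)$ of complex structures and $J_i$-holomorphic two-forms on a fixed neighbourhood of $Z$, converging to $(J,\theta)$ in $C^\infty$. For large $i$ the divisor $Z^{(i)}$ of $\theta_i$ is compact, so it defines a germ.

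**Proposition 5.1.** *A fibred nef germ with $Z$ connected has a perturbation by fibred nef germs such that one of the following holds.*

1. *The perturbed germs have smaller defect.*
2. *$Z^{(i)}=mF_i$ with $F_i$ smooth, and either $m=1$ or every component of $F_i$ has genus one.*

*Proof.* **Step 1: normal forms.** Choose the coordinate $z$ so that, over $|z|\le3$, the curve $Z_{\mathrm{red}}$ consists of $r$ disjoint sections. Let $k=\deg Z$. Near a section of multiplicity $m$, choose a fibre coordinate $w$ with $\theta=w^m\,dw\wedge dz$. Put
$$\Delta_0=\{|z|<2\},\qquad\Delta_\infty=\{|z|>1\}\cup\{\infty\}.$$

The sheaf $\mathcal E=z_*(K_U|_Z)$ is a vector bundle of rank $k$. Since $K_U=\mathcal O(Z)$,
$$\chi(\mathcal E)=\tfrac12Z\cdot(Z-K_U)=0.$$
The part of $Z$ over $\mathbf P^1\setminus\{0\}$ has a Stein neighbourhood [Siu]. On it, lift a basis of $\mathcal E|_{\mathbf P^1\setminus\{0\}}$ to two-forms $\eta_1,\dots,\eta_k$. For small $x\in\mathbf C^k$, put $\theta_x=\theta+\sum x_a\eta_a$.

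Work near one section, over the annulus $\Delta_0\cap\Delta_\infty$. Apply the normal form for unfoldings of $w^{m+1}$ [Lev] to a fibrewise primitive of $\theta_x/dz$. It gives holomorphic functions $\phi(w,z,x)$ and $b_j(z,x)$, equal to $w$ and $0$ at $x=0$, such that
$$\theta_x=\Big(\phi^m+\sum_{j=0}^{m-2}b_j\phi^j\Big)\,d\phi\wedge dz.\tag{3}$$
These functions are unique, by induction on the order in $x$, because
$$(\dot\phi,\dot b)\mapsto\partial_w(w^m\dot\phi)+\sum\dot b_jw^j$$
is bijective. So they are single-valued on the annulus.

Put $e=\phi(0,z,x)$. Modulo $w^m$, the first variation of (3) is
$$\Big(m\,\dot e\,w^{m-1}+\sum\dot b_jw^j\Big)\,dw\wedge dz.$$
Collecting all $r$ sections gives a map $x\mapsto(b,e)\in\mathbf C^{k-r}\times\mathbf C^r$. It is a local biholomorphism, and its derivative at $0$ is a transition function for $\mathcal E$.

**Step 2: regluing.** Let $x(z)$ be small and holomorphic on $\Delta_\infty$, and suppose that $b(z,x(z))$ extends holomorphically to $\Delta_0$. Use the form $\theta_{x(z)}$ over $\Delta_\infty$. Over $\Delta_0$, use the forms
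$$\Big(w^m+\sum b_j(z)w^j\Big)\,dw\wedge dz.$$
By (3), these forms glue under $w\mapsto\phi(w,z,x(z))$.

The gluing map is close to the identity. With a cut-off function in $z$, it extends to a fibre-preserving diffeomorphism over $\Delta_0$. So any sequence of such functions $x(z)$ tending to zero gives a perturbation by fibred germs.

These germs are nef. Indeed, a component of $Z^{(i)}$ is homologous in $U$ to a combination of components of $Z$. The coefficients are its intersection numbers with small discs in a fibre of $z$, so they are non-negative. Also $Z^{(i)}$ and $Z$ both represent $c_1(K_U)$.

**Step 3: there are many solutions.** For an integer $\nu\ge0$, glue neighbourhoods of the zero sections of $\Delta_\infty\times\mathbf C^k$ and $\Delta_0\times\mathbf C^k$ by
$$x\mapsto(b,z^\nu e).$$
This gives a germ of a complex manifold $Y_\nu\to\mathbf P^1$ along a section. The normal bundle of the section has Euler characteristic $\chi(\mathcal E)+r\nu=r\nu$.

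The deformation space of a compact submanifold has dimension at least $h^0-h^1$ of its normal bundle. So the space of nearby sections has dimension at least $r\nu$. Every such section satisfies the hypothesis of Step 2.

**Step 4: the solutions with $b\equiv0$.** Write $Z=\sum_m mZ_m$, where $Z_m$ is the reduced union of the components of multiplicity $m$. Put
$$\mathcal E'=\bigoplus_mz_*\mathcal O_{Z_m}(Z_m),\qquad\chi(\mathcal E')=-\tfrac12\sum_mZ_m\cdot(Z-Z_m).$$
Lifting bases as in Step 1 gives deformations $Z_m(y)$ over $\Delta_\infty$, for small $y\in\mathbf C^r$.

In each fibre of $z$, the map $x\mapsto\operatorname{div}\theta_x$ is a local isomorphism to the $k$-th symmetric power of the fibre. So there is a holomorphic map $x(z,y)$ with
$$\operatorname{div}\theta_{x(z,y)}=\sum_m mZ_m(y).$$
Over the annulus, this map has $b=0$. Moreover, $y\mapsto e$ is a local biholomorphism whose derivative is a transition function for $\mathcal E'$.

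Gluing by $y\mapsto z^\nu e$ gives a germ $Y'_\nu\to Y_\nu$. The normal bundle of its zero section is $\mathcal E'(\nu)$. For large $\nu$, the nearby sections of $Y'_\nu$ therefore form a manifold of dimension $r\nu+\chi(\mathcal E')$.

Every sufficiently small section of $Y_\nu$ with $b\equiv0$ comes from one of these. To see this, decompose its divisor over $\Delta_\infty$ by multiplicities, as $\sum mZ'_m$. Over the annulus, $Z'_m$ is close to $Z_m$. As the section tends to zero, Montel's theorem gives subsequential limits of $Z'_m$. Each limit is supported on $Z$ and equals $Z_m$ over the annulus, so it equals $Z_m$. Thus $Z'_m=Z_m(y(z))$ for a small holomorphic function $y(z)$.

**Step 5: conclusion.** Write $Z=\sum n_iC_i$. For $A=\sum a_in_iC_i$ we have
$$A\cdot(Z-A)=\sum_ia_i(1-a_i)\,n_i\,Z\cdot C_i+\sum_{i<j}(a_i-a_j)^2n_in_j\,C_i\cdot C_j.$$
Take $A=Z_m$. Since the germ is nef, this shows that $\chi(\mathcal E')\le0$.

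Suppose that $\chi(\mathcal E')<0$. By Steps 3 and 4, there are arbitrarily small sections with $b\not\equiv0$. A polynomial $w^m+\sum_{j\le m-2}b_jw^j$ with $b\ne0$ has at least two distinct roots. So the defect drops, and (1) holds.

Suppose that $\chi(\mathcal E')=0$. Since $Z$ is connected, $Z=mZ_m$ for a single $m$. If $m>1$, we also get $Z\cdot C_i=0$ for all $i$. Apply Step 2 to $x(z,y)$ for a general small constant $y$. This is allowed because $b\equiv0$. By Sard's theorem, $Z_m(y)$ is smooth, so the new divisor is $m$ times a smooth curve. If $m>1$, each of its components $F$ has $mF^2=K_U\cdot F=0$, and hence genus one. So (2) holds. ∎

## 6. Surfaces with $p_g>0$

### 6.1. Local classes

We use the following standard properties of symplectic virtual classes.

**(V1)** For a tame almost complex structure, a compact open subset of the space of stable maps has a virtual class [LT1]. The construction is local near these maps. The resulting classes on $\overline M_{g,n}$ are additive, compatible with finite covers of the target, and constant in compact open families over a path of tame structures.

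**(V2)** For a projective target, this class is the algebraic virtual class [LT2, Si].

All our germs carry a symplectic form taming $J$. Given a germ, put $\alpha=\operatorname{Re}\theta$ and choose a Hermitian metric. Define $K_\alpha$ by $\langle u,K_\alpha v\rangle=\alpha(u,v)$. Then $K_\alpha$ anticommutes with $J$, and $K_\alpha^2=-|\alpha|^2$. Lee's almost complex structure [Le] is
$$J_\alpha=\frac{(1-|\alpha|^2)J-2K_\alpha}{1+|\alpha|^2}.$$
It equals $J$ along $Z$, is tame where $\alpha$ is small, and satisfies
$$\alpha(v,J_\alpha v)=\frac{2|\alpha|^2|v|^2}{1+|\alpha|^2}.\tag{4}$$
Thus a non-constant $J_\alpha$-stable map on which $\alpha$ integrates to zero has image in $Z$.

For $0\ne\beta\in H_2(U)=H_2(Z)$, the space of $J_\alpha$-stable maps is therefore the compact space $\overline M_{g,n}(Z,\beta)$. By (V1), it defines *local classes* with insertions in $H^*(Z)$, as in [LP1]. They do not depend on the metric or on a non-zero constant factor in $\theta$. We call the germ *tautological* if all its local classes are.

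**Lemma 6.1.** *A germ that has a perturbation by tautological germs is tautological.*

*Proof.* Fix $g$, $n$ and $\beta$. Multiply $\theta_i$ by a complex number of modulus one so that $\alpha_i=\operatorname{Re}\theta_i$ integrates to zero on $\beta$. Pass to a subsequence on which these numbers converge, and rescale $\theta$ by their limit. For convergent Hermitian metrics, we then have $J_{\alpha_i}\to J_\alpha$.

Fix a relatively compact neighbourhood $U'$ of $Z$. By Gromov compactness, for structures close to $J_\alpha$, no stable map of genus $g$ and class $\beta$ in $\overline{U'}$ touches the boundary. Apply (V1) to a short path from $J_\alpha$ to $J_{\alpha_i}$, for large $i$. It shows that the local class is computed by the $J_{\alpha_i}$-stable maps in $U'$.

By (4), these maps lie in $Z^{(i)}$. So the class is a finite sum of local classes of the perturbed germ. ∎

Suppose now that $Z=mF$, with $F$ smooth and connected and with normal bundle $N$. In the deformation to the normal cone of $F$, the forms $t^{-m-1}\theta$ extend over $t=0$ with constant divisor $mF$. By (V1), we may assume that $U$ is the total space of $N$. Then $N^{m+1}\cong K_F$, and locally $\theta=w^m\,dw\wedge dz$.

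**Proposition 6.2.** *If $m=1$, the germ is tautological.*

*Proof.* If $F=\mathbf P^1$, then $N=\mathcal O(-1)$. Scaling $\theta$ to zero does not change the moduli space. So the local classes are Gromov–Witten classes of the toric surface $\mathrm{Bl}_{\mathrm{pt}}\mathbf P^2$.

Let $F$ have positive genus. The Main Theorem of [LP2] (see also [Zi]) computes the local class in $H_*(\overline M_{g,n}\times F^n)$. It is the push-forward of
$$e(\mathcal Ob)\cap[\overline M_{g,n}(F,d)]^{vir}.$$
Here $\mathcal Ob$ is the bundle of cokernels of the injective operators $\bar\partial+R$ on $f^*N$, where $Rw$ is the normal part of $-(\nabla_wK_\alpha)J\,df$. It is oriented by the homotopy $\bar\partial+\tau R$ to a complex-linear operator. By Theorem 4.2, it suffices to show that $e(\mathcal Ob)=\varepsilon$.

We have $p(w,w')=(\nabla_w\theta)(w',df)$ and $(\nabla_w\alpha)(u,v)=\langle u,(\nabla_wK_\alpha)v\rangle$. Hence $\operatorname{Re}(pw\wedge Rw)$ is a non-zero constant times the density $|(\nabla_wK_\alpha)df|^2$. After rescaling $p$, we get
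$$\operatorname{Re}\int pw\wedge Rw\ge0,$$
with equality only if $w$ vanishes on all non-contracted components.

Take $A\to B$, the chain map $j$, and the form (1) as in §4.1. Extend $c(w,b)$ and $w^\sharp$ to all sections $w$ by the same integral. Put
$$A_\tau=\{(w,b):(\bar\partial+\tau R)w=j_1b\}.$$
At $\tau=0$ the defining operator is surjective, and $a\mapsto(j_0a,da)$ identifies $A$ with $A_0$. By compactness of the moduli space and the linear gluing estimates that construct $\mathcal Ob$ [LP2, §§4–6], the operators remain surjective for $0\le\tau\le\tau_0$, for some $\tau_0>0$. Their kernels $A_\tau$ form a vector bundle.

Define $s_\tau:A_\tau\to B$ by
$$s_\tau(w,b)=b+(1-\tau/\tau_0)\,w^\sharp.$$
Since $\int pw\wedge\bar\partial w=0$, we have
$$\operatorname{Re}c(w,s_\tau(w,b))=\tau\operatorname{Re}\int pw\wedge Rw+(1-\tau/\tau_0)|w^\sharp|^2.$$
Suppose that $\tau>0$ and $s_\tau(w,b)=0$. Then $w$ vanishes on the non-contracted components. So $w^\sharp=0$, $b=0$ and $Rw=0$. Thus $w$ is holomorphic, and hence zero.

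It follows that every $s_\tau$ is injective. At $\tau=0$ the cokernel is $B/sA$. At $\tau=\tau_0$ it is the cokernel of $\bar\partial+\tau_0R$, which is isomorphic to $\mathcal Ob$ by rescaling $\alpha$. The orientations agree by their definitions. ∎

**Proposition 6.3.** *If $F$ has genus one, the germ is tautological for every $m$.*

*Proof.* The bundle $N$ is torsion. Use the decomposition $M'\sqcup M''$ of Lemma 4.3.

For $M''$, scale $\theta$ to zero. Since $H^0(f^*N)=0$, this part of the moduli space does not change. Apply (V2) to $\mathbf P(N\oplus\mathcal O)$. The virtual class is $e(R^1\pi_*f^*N)\cap[M'']^{vir}$, and its contribution is tautological by Lemma 4.3.

The maps in $M'$ are those that lift to the finite cover $F'\times\mathbf C$ of $U$. By (V1), their contribution is a rational multiple of a local class of $(F'\times\mathbf C,\ w^m\,dw\wedge dz)$. The perturbation $(w^m-1/i)\,dw\wedge dz$, for $i=1,2,\dots$, has smooth reduced divisors. So Lemma 6.1 and Proposition 6.2 apply. ∎

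### 6.2. Proof of Theorem A(1)

First, every fibred nef germ is tautological. We induct on the defect. Stable maps are connected, so we may assume that $Z$ is connected. Apply Proposition 5.1. In case (1), the perturbed germs are tautological by induction. In case (2), they are tautological by Propositions 6.2 and 6.3. Lemma 6.1 completes the induction.

Now let $S$ be a smooth projective surface with $p_g>0$. Its minimal model $S_0$ has nef canonical class. Choose a non-zero holomorphic two-form on $S_0$, with divisor $Z_0$.

A general pencil of hyperplane sections has no base points or critical points on $Z_0$, and none of its members contains a component of $Z_0$. So the germ along $Z_0$ is fibred and nef, and hence tautological.

By deformation invariance, we may assume that $S$ is the blow-up of $S_0$ at distinct points outside $Z_0$. The pulled-back form $\theta$ vanishes along $Z_0$ and, with multiplicity one, along disjoint exceptional curves. By Proposition 6.2, its whole germ is tautological.

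Scale $\theta$ so that $J_\alpha$ is tame on all of $S$. For a non-zero effective class $\beta$, we have $\int_\beta\alpha=0$. By (4), (V1) and (V2), the class $\Omega^S_{g,\beta}(\gamma_1,\dots,\gamma_n)$ is a finite sum of local classes. It is therefore tautological. The case $\beta=0$ is (F1). ∎
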